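\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Enter}{\textsc{Join}}

\title{The $k$ Smallest Spanning Trees in Near-Linear Time\\
via Dynamic-Oracle Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the bases of any weighted matroid can be listed in order of
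weight with polylogarithmic delay. The algorithm is deterministic and runs in
the dynamic-oracle model of Blikstad, Mukhopadhyay, Nanongkai, and Tu
[STOC'23]. It determines the complexity of the $k$ smallest spanning trees
problem up to logarithmic factors.

\medskip\noindent\textbf{Spanning trees.}
We find the $k$ smallest spanning trees of a graph $G=(V,E)$ in
$O(|E|\,\alpha(|E|,|V|)+k\log^3k)$ time. To our knowledge, the best previous
bound was $\tO(|E|+k\sqrt{\min(k,|V|)})$, from the work of Frederickson
[FOCS'91] and Eppstein, Galil, Italiano, and Nissenzweig [FOCS'92].
Near-linear time was known for planar graphs.

\medskip\noindent\textbf{Matroid bases.}
For a matroid on $n$ elements, we spend $O(n\log n)$ time on preprocessing and
then $O(\log^2k\log n)$ worst-case time on the $k$-th basis. These bounds count
all operations of a dynamic \emph{independence} oracle. They give
$\tO(n+k)$ time for other classes at once, such as job scheduling matroids.
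\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A $k$-best problem asks for the $k$ cheapest solutions of an optimization
problem; see \cite{Epp14} for a survey. Ideally this should cost about as much
as finding one optimum, plus a small amount for each further solution. For
shortest paths, Eppstein \cite{Epp98} achieved exactly this, with running time
$O(|E|+|V|\log|V|+k)$.

The analogous problem for spanning trees has resisted such a bound. In the
\emph{$k$ smallest spanning trees} problem, we receive a connected graph
$G=(V,E)$ with real edge weights. We must list $k$ distinct spanning trees so
that no unlisted tree is lighter than a listed one (or all trees, if there are
fewer than $k$). A series of papers from 1977 to 1997 reduced the cost per tree
from about $|E|$ to about $\sqrt{\min(k,|V|)}$; see Table~\ref{tab:history}.
We know of no later polynomial improvement. For $k=|V|$ on a sparse graph, the
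bound has stayed at $|V|^{3/2}$, although Frederickson \cite{Fre97} obtained
$O(|V|+k\log^3|V|)$ for planar graphs.

\emph{Can the $k$ smallest spanning trees of every graph be found in
$\tO(|E|+k)$ time? If so, is the reason special to graphs, or does it hold for
all matroids?}

\begin{table}[ht]
\centering
\caption{Running times for the $k$ smallest spanning trees. Throughout, $\tO$
hides factors polylogarithmic in the input size and in $k$.}
\label{tab:history}
\medskip
\begin{tabular}{l|l}
\textbf{reference} & \textbf{running time}\\\hline
Gabow \cite{Gab77}; Katoh, Ibaraki, Mine \cite{KIM81} & $\tO(k|E|)$\\
Frederickson \cite{Fre85} & $\tO(|E|+k^2\sqrt{|E|})$\\
Eppstein \cite{Epp92} & $\tO(|E|+k^2)$\\
Frederickson \cite{Fre97} & $\tO(|E|+k\sqrt{\min(k,|E|)})$\\
Eppstein, Galil, Italiano, Nissenzweig \cite{EGIN97}
  & $\tO(|E|+k\sqrt{\min(k,|V|)})$\\\hline
this paper & $O(|E|\,\alpha(|E|,|V|)+k\log^3k)$
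\end{tabular}
\end{table}

\paragraph{The Best-Swap Bottleneck.}
The fastest earlier algorithms split the spanning trees into classes by forcing
and forbidding edges. The second-best tree of a class is obtained from its best
tree by the cheapest swap of two edges. They therefore maintain the cheapest
swap in a changing graph, and this is where the square root arises. Later
dynamic minimum spanning tree algorithms do not directly help. The search
returns to old versions of the graph, which invalidates amortized bounds such as
that of \cite{HLT01}. Worst-case algorithms such as \cite{NSW17} maintain the
tree, but not its cheapest swap.

\paragraph{Dynamic Oracle.}
We take a different route, using the model of Blikstad, Mukhopadhyay,
Nanongkai, and Tu \cite{BMNT23}. They charge a matroid query by its distance
from an earlier query. An algorithm that is fast under this charge is fast on
every matroid whose oracle has a good dynamic data structure. They applied this
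idea to matroid intersection and union. We apply it to enumeration, and need
only the independence version of their model.

\begin{definition}[Dynamic-independence-oracle model {\cite{BMNT23}}]
\label{def:oracle}
The algorithm holds a growing collection of \emph{query-sets}, initially just
$\emptyset$. In one operation it may create a query-set by adding one element
to, or removing one element from, any query-set it holds. It may also ask, in
one operation, whether a query-set is independent. Every operation counts as
one unit of time.
\end{definition}

\paragraph{Algorithms.}
We answer both questions. Let $n$ be the number of elements of the matroid and
$r$ its rank. Writing out each basis would take $r$ steps, so the output is
implicit, as in earlier work. The lightest basis $T$ is written in full. Every
other basis is given by its weight and by its difference from $T$.

\begin{theorem}\label{thm:matroid}
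There is a deterministic algorithm in the dynamic-independence-oracle model
that, after $O(n\log n)$ preprocessing time, outputs every basis of a weighted
matroid exactly once, in nondecreasing order of weight. The $k$-th basis has at
most $\log_2k$ elements outside $T$. The worst-case time between the $k$-th
output and the next is $O(\log^2(k+1)\log n)$, and only $O(\log(k+1)\log n)$ of
these operations are independence queries.
\end{theorem}

\begin{theorem}\label{thm:trees}
Let $G=(V,E)$ be a connected weighted multigraph.
(I) The spanning trees of $G$ can be listed in nondecreasing order of weight by
a deterministic algorithm with $O(|E|\log|E|)$ preprocessing time and
worst-case delay $O(\log^2(k+1)\log|E|)$ after the $k$-th tree.
(II) For a given $k\ge2$, the $k$ smallest spanning trees can be found in
$O(|E|\,\alpha(|E|,|V|)+k\log^3k)$ deterministic time, or in
$O(|E|+k\log^3k)$ expected time.
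\end{theorem}

Reading the input and writing the output takes $\Omega(|E|+k)$ time, so
Theorem~\ref{thm:trees} is optimal up to polylogarithmic factors. Its cost per
tree beats the earlier one whenever $\log^3k=o(\sqrt{|V|})$, and in particular
whenever $k$ is polynomial in $|V|$. We claim no improvement for larger $k$.

\paragraph{Related Work.}
For general matroids, the partitioning methods of Murty \cite{Mur68}, Lawler
\cite{Law72}, and Hamacher and Queyranne \cite{HQ85} solve a new optimization or
best-swap problem for each basis. We are not aware of an earlier algorithm with
polylogarithmically many queries per basis, even when a query about an arbitrary
set has unit cost. A single minimum-weight basis can be maintained under
deletions with $\tO(\sqrt r)$ dynamic rank operations per update \cite{BMNT23},
and under insertions and deletions with $O(\log n)$ unrestricted rank queries
\cite{dVG25}. Neither result maintains the cheapest swap. If a query instead
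costs the size of the queried set, then even approximating the rank costs
$\Omega(n^2)$ \cite{BHJM26}, so Theorem~\ref{thm:matroid} has no analogue under
that charge.

\subsection{Techniques}

\paragraph{One Static Binary Search Tree.}
The circuit binary search tree of \cite[Section 4]{BMNT23} prepares query-sets
for the binary search of \cite{CLSSW19,Ngu19}. It can be searched with respect
to any basis, at a cost proportional to the distance from the basis it was built
for. In matroid intersection that distance grows, so the tree has to be rebuilt
periodically. In our problem the first $k$ bases all lie within distance
$\log_2k$ of $T$. One tree, built once, serves the entire enumeration.

\paragraph{Pivot Lists.}
This makes any given candidate cheap to evaluate, but each basis still has about
$n$ possible extensions. Our main contribution is a way to find the cheap
extensions without looking at the others. We show that the interaction between
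two entering elements is either trivial or governed by an ultrametric. We
explore this ultrametric lazily, and pay for each step with a basis that has
just been output. Locating a point by comparing it with representatives is
familiar from tree reconstruction \cite{Hei89}. Describing solutions by their
deviations from an optimum, and sharing candidates through persistent data
structures, follows the spirit of \cite{Epp98}.

\subsection{Organization}
Section~\ref{sec:overview} outlines the algorithm, and Section~\ref{sec:prelim}
fixes notation. Section~\ref{sec:bst} describes the search tree.
Section~\ref{sec:entering} is the core of the paper.
Section~\ref{sec:bases} completes the proof of Theorem~\ref{thm:matroid}, and
Section~\ref{sec:apps} derives Theorem~\ref{thm:trees}.
Section~\ref{sec:open} lists open problems.

\section{Technical Overview}\label{sec:overview}

Write each basis as $T-X+Y$, and call $Y$ its \emph{entering set}. Let $c(Y)$ be
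the weight of the lightest basis with entering set $Y$, minus the weight of $T$.
The function $c$ is strictly increasing under inclusion. A set $Y$ is thus
preceded by all of its $2^{|Y|}-1$ proper subsets, which gives the logarithmic
bound on the distance. Once $Y$ is fixed, the possible sets $X$ are the bases of
a matroid of rank $|Y|$. Lawler's method is fast at such a small rank. The
difficulty is to list the entering sets themselves in order of $c$.

\paragraph{Pairs.}
Consider first the entering sets of size two. An element $e$ that enters alone
displaces one element of $T$, whose position in weight order we call the
\emph{level} of $e$. If $e$ and $g$ have different levels, then
$c(\{e,g\})=c(\{e\})+c(\{g\})$, and such pairs are easy to list in order. If
they have the same level, they compete for one element of $T$, and the sum is
only a lower bound. We cannot afford to check every pair with a small lower
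bound. For instance, $s$ parallel edges give $\binom s2$ such pairs, and none of
them is independent.

Two elements of the same level displace a second element of $T$, at some
position $D(e,g)$. This function is an ultrametric. Take the lightest element
$p$ of the level as a \emph{pivot}, and label every other element $e$ of the
level by $D(p,e)$. If $e$ and $g$ have different labels, then $D(e,g)$ is the
larger label. The exact cost of the pair is then known without a query, and
range-minimum searches list these pairs in order.

Elements with equal labels are passed to a sublist, which has its own pivot.
This recursion may be deep. However, if $e$ and $g$ have equal labels, then
$\{e,g\}$ costs at least as much as $\{p,e\}$. So $e$ need not move to the
sublist until $\{p,e\}$ is output, and that output pays for the move.

\paragraph{Larger Sets.}
The same argument applies on top of any entering set $Y$. Suppose the extensions
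$Y+e$ are being produced in order. We let $Y+e$ be extended only by elements $g$
for which $Y+g$ was produced earlier. Finding those extensions is the pair
problem for $Y$, and its answers feed the pair problem for $Y+e$. All these
processes share one priority queue, and each extraction triggers only a constant
number of updates.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Let $\cM$ be a matroid on a ground set $U$ with $|U|=n\ge2$, rank $r\ge1$, and
weights $w$. We write $A+e$ and $A-e$ for adding and removing an element, and
likewise for sets. For a basis $B$ and $f\notin B$, the unique circuit in $B+f$
is $C(B,f)$. We assume that weights can be added, subtracted, and compared in
constant time, and that a machine word holds a pointer.

To break ties, number the elements arbitrarily and replace the weight of element
$i$ by the pair $(w(i),i)$. Pairs are added coordinatewise and compared
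lexicographically. Sorting bases by the new weights also sorts them by the old
ones. Hence we assume that \emph{elements have distinct weights}. Different
bases may still have equal weight.

We use the following standard facts (see, e.g., \cite{Oxl11}). The first two
also hold with ``light'' and ``heavy'' interchanged.

\begin{fact}\label{fact:standard}
\begin{enumerate}
\item[(i)] The lightest basis is unique. It consists of the elements that are
not spanned by lighter elements.
\item[(ii)] Let $x$ lie in the lightest basis $B$. Some basis avoids $x$ if and
only if $B-x+y$ is a basis for some $y\notin B$. In that case the lightest such
$y$ gives the lightest basis avoiding $x$.
\item[(iii)] If $g\in\spn(A+e)\setminus\spn(A)$, then $\spn(A+e)=\spn(A+g)$.
\end{enumerate}
\end{fact}

\paragraph{Entering Sets.}
Let $T=\{t_1,\dots,t_r\}$ be the lightest basis, indexed so that the weights
$w_i:=w(t_i)$ increase. Put $T_i=\{t_1,\dots,t_i\}$ and $\bar T=U\setminus T$.
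An \emph{entering set} is an independent subset $Y$ of $\bar T$. For such a set,
define
\[
R(Y)=\{t_i: t_i\in\spn(Y\cup T_{i-1})\},\qquad
B_Y=T-R(Y)+Y,\qquad c(Y)=w(Y)-w(R(Y)).
\]
By Fact~\ref{fact:standard}(i) applied to $(\cM/Y)|T$, the set $B_Y$ is the
lightest basis $B$ with $B\setminus T=Y$. Its weight is $w(T)+c(Y)$. The
\emph{level} of $g\in\bar T\setminus Y$ with respect to $Y$ is
\[
\lev_Y(g)=\min\{i\ge0: g\in\spn(Y\cup T_i)\}.
\]

\begin{lemma}\label{lem:one}
Let $Y$ be an entering set, $g\in\bar T\setminus Y$, and $j=\lev_Y(g)$.
\begin{enumerate}
\item[(i)] The number $j$ is the largest index with $t_j\in C(B_Y,g)$, or $0$ if
this circuit avoids $T$.
\item[(ii)] The set $Y+g$ is independent if and only if $j\ge1$. In that case
$R(Y+g)=R(Y)+t_j$, and $c(Y+g)=c(Y)+w(g)-w_j>c(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Y\cup T_i$ has the same span as $Y\cup(T_i\setminus R(Y))$, which is a
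subset of $B_Y$. A subset of $B_Y$ spans $g$ exactly when it contains
$C(B_Y,g)-g$. This gives (i).

The first claim of (ii) is the definition of level $0$. Let $j\ge1$. We have
$t_i\in R(Y)$ exactly when $\rank(Y\cup T_i)=\rank(Y\cup T_{i-1})$. Adding $g$
to $Y$ raises $\rank(Y\cup T_i)$ by one for $i<j$, and leaves it unchanged for
$i\ge j$. So the only change to $R(Y)$ is that it gains $t_j$. Finally,
$g\notin T$ is spanned by the elements of $T$ that are lighter than $g$. Hence
$w_j<w(g)$.
\end{proof}

\section{Binary Search Tree}\label{sec:bst}

After finding $T$, our algorithm accesses the matroid through a single
operation.

\begin{definition}[Circuit search]
Let $X\subseteq T$ and $Y\subseteq\bar T$ be such that $B=T-X+Y$ is a basis. Let
$f\notin B$ and $1\le z\le r+1$. Then $\Search(X,Y,f,z)$ returns the largest
$i<z$ with $t_i\in C(B,f)-f$, or $0$ if there is none. The \emph{distance} of
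the search is $|X|=|Y|$.
\end{definition}

By Lemma~\ref{lem:one}(i), $\lev_Y(g)=\Search(R(Y),Y,g,r+1)$. The next lemma is
the circuit binary search tree of \cite{BMNT23}, with its leaves arranged by
weight.

\begin{lemma}\label{lem:bst}
In the dynamic-independence-oracle model, we can compute $T$ and build a data
structure in $O(n\log n)$ time, after which a search at distance $d$ takes
$O((d+1)\log n)$ time and $O(\log n)$ independence queries.
\end{lemma}

\begin{proof}
After sorting, the greedy algorithm finds $T$ with $O(n)$ operations. Build a
balanced binary tree whose leaves are $t_1,\dots,t_r$ in this order. For a tree
vertex $v$, let $J_v$ be the set of leaves below $v$, and prepare the query-set
$Q_v=T\setminus J_v$. The root has the empty set. The set of any other vertex is
obtained from that of its parent by inserting the leaves below its sibling. This
takes $O(r\log r)$ operations in total.

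The set $C(B,f)-f$ meets $J_v$ if and only if $(B\setminus J_v)+f$ is
independent. We obtain the latter set from $Q_v$ by removing $X$ and then
inserting $Y+f$. So this test takes $O(d+1)$ operations, one of which is a query.
Split $T_{z-1}$ into $O(\log n)$ sets $J_v$ and test them from right to left. If
all tests fail, return $0$. Otherwise descend from the first successful vertex
to a leaf, moving to the right child whenever its test succeeds.
\end{proof}

\section{Enumerating Entering Sets}\label{sec:entering}

In this section we prove the following.

\begin{theorem}\label{thm:entering}
Given $T$, a deterministic algorithm reports every entering set $Y$ exactly
once, together with $R(Y)$ and $c(Y)$, in nondecreasing order of $c(Y)$. Its
preprocessing takes $O(n\log n)$ time and at most $n$ searches at distance $0$.
The $k$-th reported set has size at most $\log_2k$. Producing it takes
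$O(\log(n+k))$ time and at most two searches at distance at most $\log_2k$.
\end{theorem}

\subsection{How Two Elements Interact}

\begin{lemma}\label{lem:two}
Fix an entering set $Y$. For distinct $e,g\in\bar T\setminus Y$ whose levels
with respect to $Y$ are positive, write $D(e,g)=\lev_{Y+e}(g)$.
\begin{enumerate}
\item[(i)] If $\lev_Y(e)\ne\lev_Y(g)$, then $D(e,g)=\lev_Y(g)$.
\item[(ii)] If $\lev_Y(e)=\lev_Y(g)$, then $D(e,g)=D(g,e)$. If $p$ is a third
element of the same level, then
\[
D(e,g)\le\max\{D(p,e),D(p,g)\},
\]
with equality whenever $D(p,e)\ne D(p,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A_i=Y\cup T_i$.

(i) Clearly $D(e,g)\le\lev_Y(g)$. Suppose that $i:=D(e,g)<\lev_Y(g)$. By
Fact~\ref{fact:standard}(iii), $\spn(A_i+e)=\spn(A_i+g)$. Thus neither $e$ nor
$g$ lies in $\spn(A_i)$, and for $i'\ge i$ the set $\spn(A_{i'})$ contains
either both or neither. So the two levels are equal, a contradiction.

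(ii) Let $\ell$ be the common level. We claim that, for every $i\ge0$,
\[
D(e,g)\le i\quad\Longleftrightarrow\quad\spn(A_i+e)=\spn(A_i+g).
\]
For $i\ge\ell$ both sides hold. For $i<\ell$ the claim is
Fact~\ref{fact:standard}(iii). The right side is an equivalence relation on the
elements of level $\ell$, which gives symmetry and the inequality. If
$D(p,e)<D(p,g)$, then the inequality $D(p,g)\le\max\{D(p,e),D(e,g)\}$ forces
$D(e,g)\ge D(p,g)$. The other case is symmetric.
\end{proof}

\subsection{The Algorithm}

\paragraph{Nodes and Offers.}
The algorithm grows a tree of \emph{nodes} with root $\emptyset$. A node stores
an entering set $Y$ together with $R(Y)$ and $c(Y)$, and its children have the
form $Y+e$. We name a node by its set. We will see that no set occurs twice.

A priority queue holds \emph{offers}. An offer consists of a node $Z$, an
element $g$, and a \emph{predicted level} $j\ge1$. We say that $g$ is offered to
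$Z$. The \emph{price} of the offer is $c(Z)+w(g)-w_j$. For now we treat offers
one by one. Section~\ref{sec:batches} stores them in batches.

\paragraph{Lists.}
Each node $Y$ owns a rooted tree of \emph{lists}. Elements are appended to lists
and are never removed. Each member of a list has an integer \emph{label} in that
list. The root is the \emph{main list} $L_Y$, and all other lists are
\emph{pivot lists}. A list $L$ has one sublist $L[j]$ for each $j\ge1$, created
when it is first used. An element $e$ joins a list of $Y$ only after the child
$Y+e$ has been created, and it does so by the following procedure.

\medskip
\noindent\textbf{Procedure $\Enter(e,L)$}, where $L$ is a list of the node $Y$.
\begin{enumerate}
\item If $L$ is the main list, let $j=\lev_Y(e)$. Offer to $Y+e$ every current
member $g$ whose label differs from $j$, using the label of $g$ as the predicted
level. Append $e$ with label $j$.
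\item If $L$ is an empty pivot list, append $e$ with label $-1$. The element $e$
is now the \emph{pivot} of $L$.
\item If $L$ is a nonempty pivot list with pivot $p$, compute
$j=\lev_{Y+e}(p)$ by one search.
\begin{enumerate}
\item Offer to $Y+e$ every current member $g$ with label greater than $j$, using
the label of $g$ as the predicted level.
\item If $j\ge1$, offer to $Y+e$ every current member with label less than $j$,
using $j$ as the predicted level. This includes the pivot.
\end{enumerate}
Then append $e$ with label $j$.
\end{enumerate}

\noindent\textbf{Main loop.}
Report $\emptyset$. Offer every non-loop $g\in\bar T$ to $\emptyset$, with
predicted level $\lev_\emptyset(g)$. While the queue is nonempty, perform the
following \emph{step}.
\begin{enumerate}
\item[(S1)] Extract an offer of minimum price, say of $g$ to $Z$ with predicted
level $j$. Create and report the child $Z+g$. Store $R(Z)+t_j$ as $R(Z+g)$, and
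the price as $c(Z+g)$.
\item[(S2)] Call $\Enter(g,L_Z)$ and then $\Enter(g,L_Z[j])$.
\item[(S3)] Suppose that the extracted offer was made by a call $\Enter(e,L)$,
where $L$ is a pivot list and $g$ is its pivot. (Then $Z=Y+e$ for the owner $Y$
of $L$, and $j$ is the label of $e$ in $L$.) In this case, call
$\Enter(e,L[j])$.
\end{enumerate}

\subsection{Correctness}

\begin{lemma}\label{lem:sound}
The following invariants hold.
\begin{enumerate}
\item[(i)] Every offer of $g$ to $Z$ has predicted level $\lev_Z(g)\ge1$. Hence
$Z+g$ is an entering set, the price is $c(Z+g)$, and (S1) stores the correct
values.
\item[(ii)] Every member of $L[j]$ is a member of $L$ with label $j$. Hence all
members of a pivot list of $Y$ have the same level with respect to $Y$.
\item[(iii)] No element joins a list twice, and no element is offered twice to
the same node.
\end{enumerate}
\end{lemma}

\begin{proof}
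We use induction over the execution. The initial offers satisfy (i) and (iii).
Invariant (ii) follows from (S2) and (S3), where in (S2) we use
$j=\lev_Z(g)$.

For (iii), fix a node $Y$ and an element $e$. Since $e$ is offered to $Y$ at
most once, it joins $L_Y$, and one sublist of $L_Y$, at most once. Having joined
a pivot list $L$, it can join a sublist of $L$ only when the single offer of the
pivot made by $\Enter(e,L)$ is extracted. So the lists of $Y$ containing $e$
form a path $L_0=L_Y,L_1,L_2,\dots$, and $e$ joins each of them once. Here
$L_{i+1}=L_i[j_i]$, where $j_i$ is the label of $e$ in $L_i$. All offers to
$Y+e$ come from these joins. If $g$ is offered by $\Enter(e,L_i)$, then its
label in $L_i$ is not $j_i$. By (ii), $g$ belongs to none of
$L_{i+1},L_{i+2},\dots$. Thus $g$ is offered to $Y+e$ at most once.

For (i), consider an offer of $g$ made by $\Enter(e,L)$, and let $D$ be as in
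Lemma~\ref{lem:two} for the owner $Y$ of $L$. We have $g\ne e$ by (iii). If $L$
is the main list, then Lemma~\ref{lem:two}(i) shows that the prediction is
$D(e,g)$. Let $L$ be a pivot list with pivot $p$. If $g=p$, the prediction is
$D(e,p)$ by definition. Otherwise the labels of $e$ and $g$ are $D(p,e)$ and
$D(p,g)$. They are different, and the prediction is the larger one. This is
$D(e,g)$ by Lemma~\ref{lem:two}(ii). In all cases the prediction is positive.
The remaining claims follow from Lemma~\ref{lem:one}(ii).
\end{proof}

The next lemma shows that postponing the move to a sublist until (S3) is safe.

\begin{lemma}\label{lem:order}
The extracted prices are nondecreasing, and elements join each pivot list in
increasing order of weight.
\end{lemma}

\begin{proof}
Assume that the prices extracted up to and including the current step are
nondecreasing. An element $e$ joins $L_Y[j]$ in a step of price
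$c(Y)+w(e)-w_j$. Next, let $L$ be a pivot list of $Y$ with pivot $p$, whose
members have level $\ell$. An element $e$ joins $L[j]$ in a step of price
\[
c(Y+e+p)=c(Y)+w(e)-w_\ell+w(p)-w_j .
\]
So for every pivot list, the price at which $e$ joins is $w(e)$ plus a constant
that depends only on the list. Weights are distinct, so all joins so far have
been in increasing order of weight.

It remains to check that no offer made in the current step is cheaper than the
extracted one. The offers made in (S2) go to $Z+g$. By Lemmas~\ref{lem:one}(ii)
and~\ref{lem:sound}(i), their prices exceed $c(Z+g)$.

Now consider the call $\Enter(e,L[j])$ in (S3), and let $p$ be the pivot of $L$.
The extracted price is $c(Y+e)+w(p)-w_j$. Any element $h$ offered by this call
belongs to $L[j]$, so $D(p,h)=j=D(p,e)$. Lemma~\ref{lem:two}(ii) gives
$D(e,h)\le j$. Also, $h$ joined $L$ after $p$, so $w(h)>w(p)$. The price of the
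new offer is therefore
\[
c(Y+e)+w(h)-w_{D(e,h)}>c(Y+e)+w(p)-w_j .\qedhere
\]
\end{proof}

By Lemma~\ref{lem:sound}, the tree of nodes has depth at most $r$ and degree at
most $n$. So the algorithm terminates, and every offer is eventually extracted.
For a node $Y$, let $F(Y)$ be the set of elements offered to $Y$ during the
complete run. This is also the final content of $L_Y$.

\begin{lemma}\label{lem:complete}
Let $e\in F(Y)$. Then $F(Y+e)$ consists of exactly those $g\in F(Y)$ that join
$L_Y$ before $e$ and for which $Y+e+g$ is independent.
\end{lemma}

\begin{proof}
We first note that if $g,e\in F(Y)$ have the same level with respect to $Y$,
then $c(Y+e)-c(Y+g)=w(e)-w(g)$. By Lemma~\ref{lem:order}, the lighter of the two
is the first to join $L_Y$, and also the first to join any pivot list that
contains both.

Let $g\in F(Y+e)$. Then $g$ joined some list of $Y$ before $e$ did. By
Lemma~\ref{lem:sound}(ii) and the note above, it also joined $L_Y$ before $e$.
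The set $Y+e+g$ is independent by Lemma~\ref{lem:sound}(i).

Conversely, suppose that $g$ joins $L_Y$ before $e$ and that $Y+e+g$ is
independent, so $D(e,g)\ge1$. If the levels of $g$ and $e$ differ, then
$\Enter(e,L_Y)$ offers $g$. Otherwise both elements join the same sublist of
$L_Y$. Let $L$ be the deepest list of $Y$ that contains both at the end of the
run. It is a pivot list, and $g$ joins it before $e$. Let $i$ and $j$ be the
labels of $g$ and $e$ in $L$. Since $e$ is not the pivot, $j\ge0$.
\begin{itemize}
\item If $g$ is the pivot, then $j=D(e,g)\ge1$, and rule 3(b) offers $g$.
\item If $i>j$, then rule 3(a) offers $g$.
\item If $0\le i<j$, then $j\ge1$, and rule 3(b) offers $g$.
\item If $i=j$, then $j\ge D(e,g)\ge1$ by Lemma~\ref{lem:two}(ii). So rule 3(b)
offers the pivot to both $Y+g$ and $Y+e$. Both offers are extracted, and by (S3)
both $g$ and $e$ join $L[j]$. This contradicts the choice of $L$.\qedhere
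\end{itemize}
\end{proof}

\begin{corollary}\label{cor:once}
Every entering set is reported exactly once.
\end{corollary}

\begin{proof}
We claim that the subtree of a node $Y$ contains exactly the independent sets
$Y\cup A$ with $A\subseteq F(Y)$, each once. We use induction from the leaves
upward. The set $A=\emptyset$ corresponds to $Y$ itself. The node $Y$ has one
child $Y+e$ for each $e\in F(Y)$. By induction and Lemma~\ref{lem:complete}, the
subtree of this child contains, once each, the independent sets $Y\cup A$ for
which $e$ is the last element of $A$ to join $L_Y$. This proves the claim. Apply
it to the root, where $F(\emptyset)$ is the set of non-loops in $\bar T$.
\end{proof}

\subsection{Storing Offers in Batches}\label{sec:batches}

A single join can make many offers, so we never write them down individually.

\begin{proof}[Proof of Theorem~\ref{thm:entering}]
Store each list as a balanced search tree ordered by the pair (label, weight).
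Each vertex of the search tree records two members of its subtree: the one
minimizing $w(g)$, and, among members with a positive label $i$, the one
minimizing $w(g)-w_i$. Insertions use path copying \cite{DSST89}, so old
versions remain available. For a list of size $s$, an insertion takes
$O(\log(s+1))$ worst-case time. So does finding either minimum over an interval
in any version. The sublists of a list are kept in a balanced dictionary indexed
by $j$.

A call $\Enter(e,L)$ offers at most two intervals of the current version of $L$:
the members with smaller labels and those with larger labels. Within one
interval, the price of $g$ is a constant plus $w(g)$ under rule 3(b). Under
rules 1 and 3(a), it is a constant plus $w(g)-w_i$, where $i\ge1$ is the label
of $g$.

We represent the offers of one interval by a \emph{batch}. It records the
version, the interval, the rule, and the call that made the offers. The queue
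holds the nonempty batches, each keyed by its lowest price. When we extract the
cheapest offer of a batch, we replace the batch by the two subintervals on
either side of that offer. The initial offers are stored as singleton batches.
This implements the queue of offers exactly, so Lemma~\ref{lem:order} and
Corollary~\ref{cor:once} give correctness.

Preprocessing computes $\lev_\emptyset(g)$ for each $g\in\bar T$ and builds the
queue. Let $Y$ be the $k$-th reported set. All its proper subsets have smaller
cost by Lemma~\ref{lem:one}(ii), so they were reported earlier. Hence
$2^{|Y|}\le k$.

The step that reports $Y$ makes at most three joins and creates at most eight
batches. The join to the main list needs no search, since the level is known
from the offer. Each other join needs at most one search, at distance at most
$|Y|$. At this time each list has at most $k$ members, and the queue has
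$O(n+k)$ batches. Copying $Y$ and $R(Y)$ takes $O(\log k)$ time. So the step
takes $O(\log(n+k))$ time apart from its searches.
\end{proof}

\section{Enumerating Bases}\label{sec:bases}

We now list the bases that share an entering set $Y$. We use the partitioning
method of Murty and Lawler \cite{Mur68,Law72}, in a form in which all
constraints are described by one threshold.

Let $\cK$ be the dual of the matroid $(\cM/Y)|T$. Its bases are the sets
$X\subseteq T$ for which $T-X+Y$ is a basis of $\cM$. A heavier $X$ gives a
lighter basis of $\cM$. A \emph{state} is a triple $(Y,X,z)$, where $X$ is a
basis of $\cK$ and $1\le z\le r+1$. Its \emph{class} is
\[
\cC(X,z)=\{X'\text{ a basis of }\cK:\ X'\setminus T_{z-1}=X\setminus T_{z-1}\}.
\]
The state is \emph{valid} if $X$ is the heaviest member of its class. The
\emph{root state} $(Y,R(Y),r+1)$ is valid, and its class contains all bases of
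$\cK$.

The \emph{successors} of $(Y,X,z)$ are defined as follows. For each $t_x\in X$
with $x<z$, compute $y=\Search(X,Y,t_x,x)$. If $y\ge1$, then $(Y,X-t_x+t_y,x)$
is a successor.

\begin{lemma}\label{lem:partition}
The successors of a valid state $(Y,X,z)$ are valid, and their classes partition
$\cC(X,z)\setminus\{X\}$.
\end{lemma}

\begin{proof}
Put $A=X\setminus T_{z-1}$. The members of $\cC(X,z)$ are the unions of $A$ with
the bases of $(\cK/A)|T_{z-1}$. By validity, $X-A$ is the heaviest basis of this
minor.

Let $X'\ne X$ be in the class, and let $x<z$ be the largest index at which the
two sets differ. Suppose that $t_x\notin X$. By Fact~\ref{fact:standard}(i),
$t_x$ is then spanned in $\cK$ by $X\setminus T_x=X'\setminus T_x$. This is
impossible, since $t_x\in X'$. So $t_x\in X\setminus X'$. It follows that
$\cC(X,z)\setminus\{X\}$ is the disjoint union, over all $t_x\in X$ with $x<z$,
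of the families
\[
\cD_x=\{X'\text{ a basis of }\cK:\ X'\setminus T_x=X\setminus T_x,\ t_x\notin X'\}.
\]

Fix such an $x$. By validity, $X\cap T_x$ is the heaviest basis of
$(\cK/(X\setminus T_x))|T_x$. Apply Fact~\ref{fact:standard}(ii) to this minor.
The family $\cD_x$ is nonempty exactly when $X-t_x+t_y$ is a basis of $\cK$ for
some $y<x$, and the largest such $y$ gives its heaviest member. With
$B=T-X+Y$, the set $X-t_x+t_y$ is a basis of $\cK$ exactly when
$t_y\in C(B,t_x)$. So the search returns this largest $y$, or $0$ if $\cD_x$ is
empty. In the former case $\cD_x=\cC(X-t_x+t_y,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
Run the preprocessing of Lemma~\ref{lem:bst} and Theorem~\ref{thm:entering}, in
$O(n\log n)$ total time. Keep a second priority queue of states, with key
$w(Y)-w(X)$. It initially holds the root state of $\emptyset$. Repeatedly
extract a state of minimum key, output $T-X+Y$, and insert the successors of the
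state. If the extracted state is a root state, also request the next entering
set from Theorem~\ref{thm:entering} and, if there is one, insert its root state.

By Lemma~\ref{lem:partition}, the states descending from the root state of $Y$
represent every basis with entering set $Y$ exactly once. Every entering set is
reported once, so every basis is output once. A successor has a larger key than
its parent, and root states arrive in nondecreasing order of $c(Y)$. So no
inserted key is smaller than the key just extracted, and the output is sorted.

At the $k$-th output, at most $k$ root states have been extracted. The current
entering set is therefore among the first $k$ reported, and its size $d$ is at
most $\log_2k$. Computing the successors takes at most $d$ searches at distance
$d$. The request, if there is one, is for at most the $(k+1)$-st entering set.
In total we make $O(\log(k+1))$ searches at distance $O(\log(k+1))$. The second
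queue holds $O(k\log(k+1))$ states. So copying and queue operations take
$O(\log^2(k+1)+\log n)$ time. Lemma~\ref{lem:bst} now gives the stated bounds.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Spanning Trees}

We could simulate the oracle with a general dynamic connectivity algorithm. It
is faster, and deterministic, to implement the search directly.

\begin{lemma}\label{lem:graph}
For the graphic matroid of a connected graph, given $T$, there is a
deterministic data structure with $O(|V|\log|V|)$ preprocessing time that
performs a search at distance $d$ in $O((d+1)\log|V|)$ time.
\end{lemma}

\begin{proof}
Root $T$, compute preorder numbers, and prepare for lowest common ancestor
queries. For each vertex $v$, store a segment tree over $\{1,\dots,r\}$ that
counts the indices of the edges on the path from the root to $v$. It is obtained
from the segment tree of the parent of $v$ by one path-copying insertion. If $u$
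is an ancestor of $v$, subtracting their counts gives the counts for the path
from $u$ to $v$. So we can find the largest index below $z$ on such a
\emph{vertical} path in $O(\log|V|)$ time.

Given $(X,Y,f,z)$, let $W$ be the set of endpoints of $X\cup Y\cup\{f\}$. Close
$W$ under lowest common ancestors, by sorting it in preorder and adding the
lowest common ancestors of consecutive pairs. Then $|W|=O(d+1)$. The smallest
subtree of $T$ containing $W$ splits into $O(d+1)$ vertical paths. Their ends
lie in $W$, and their inner vertices have degree two in the subtree and lie
outside $W$. Each edge of $X$ is one of these paths.

Form a graph on $W$ with one edge for each path. Remove $X$, and then add $Y$
and $f$. The parts of $T$ outside the subtree are pendant trees, which contain
no edge of $C(B,f)$. So the unique cycle of the small graph corresponds to
$C(B,f)$. Find this cycle in $O(d+1)$ time, query each vertical path on it other
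than $f$, and return the largest answer, or $0$ if there is none.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
For (I), compute $T$ by Kruskal's algorithm, and use Lemma~\ref{lem:graph} in
place of Lemma~\ref{lem:bst} in the proof of Theorem~\ref{thm:matroid}.

For (II), we first shrink the graph by the reduction of Eppstein \cite{Epp92},
which we recall. For an edge $e$, let $\delta(e)$ be the smallest weight
increase among spanning trees that differ from $T$ on $e$, or $\infty$ if there
is no such tree. A finite value is attained by a single swap. The tree $T$ and
all values $\delta(e)$ can be computed in $O(|E|\,\alpha(|E|,|V|))$
deterministic time \cite{Cha00,Tar82}, or in $O(|E|)$ expected time
\cite{KKT95,DRT92}.

Keep $k$ non-tree edges with the smallest values of $\delta$ (all of them, if
there are fewer), and delete the other non-tree edges. Suppose that some
spanning tree is lost. It contains a deleted edge $f$, so its weight is at least
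$w(T)+\delta(f)$. The best swaps of the $k$ kept edges give $k$ distinct
surviving trees of at most this weight. So it suffices to solve the problem in
the smaller graph.

Now recompute $\delta$. Keep $k$ tree edges with the smallest values (again all,
if there are fewer), and contract the other tree edges. The same argument
applies. The resulting graph has at most $2k$ edges, and its minimum spanning
tree is the image of $T$. By (I), its $k$ smallest spanning trees take
$O(k\log^3k)$ time.
\end{proof}

\subsection{Other Matroids}

\begin{corollary}\label{cor:other}
Suppose that a data structure of polynomial size maintains whether a set is
independent, under insertions and deletions, in worst-case time $\tau\ge1$ per
operation. After its initialization, the $k$ lightest bases can be found in
$\tO((n+k)\tau)$ time.
\end{corollary}

\begin{proof}
As in \cite{BMNT23}, make the data structure fully persistent, for example by
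keeping its memory in a balanced tree with path copying. It then implements
Definition~\ref{def:oracle} in $\tO(\tau)$ time per operation. Apply
Theorem~\ref{thm:matroid}.
\end{proof}

For example, take $n$ unit-length jobs with release times and deadlines, over
$\mu$ time slots. The sets of jobs that can be scheduled on one machine form a
convex transversal matroid. Its rank can be maintained in polylogarithmic
worst-case time after $\tO(n+\mu)$ initialization \cite[Appendix B]{BMNT23}.
Applying Corollary~\ref{cor:other} to the negated profits, we find the $k$ most
profitable maximal schedulable sets in $\tO(n+\mu+k)$ time.

\section{Open Problems}\label{sec:open}

\begin{itemize}
\item \textbf{Logarithmic Factors.} Can the $k$ smallest spanning trees be found
in $O(|E|+k)$ expected time, if the output is unsorted and each tree is given as
a change to another listed tree? Our cost per tree is dominated by the searches
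of Section~\ref{sec:bases}. Those of Section~\ref{sec:entering} cost one
logarithmic factor less.
\item \textbf{Arborescences.} The algorithm of \cite{CFM80} for the $k$ best
arborescences spends $\tO(|E|)$ time on each solution. Is $\tO(|E|+k)$ total
time possible? Our method does not apply directly, because even the second-best
arborescence may be far from the best one.
\end{itemize}

\begin{thebibliography}{CLSSW19}
\small

\bibitem[BHJM26]{BHJM26}
K.~Banihashem, M.~Hajiaghayi, M.~JafariRaviz, and D.~Mittal.
Matroid algorithms under size-sensitive independence oracles.
arXiv:2605.00201, 2026.

\bibitem[BMNT23]{BMNT23}
J.~Blikstad, S.~Mukhopadhyay, D.~Nanongkai, and T.-W.~Tu.
Fast algorithms via dynamic-oracle matroids.
\emph{STOC}, 2023. arXiv:2302.09796.

\bibitem[CFM80]{CFM80}
P.~M.~Camerini, L.~Fratta, and F.~Maffioli.
The $k$ best spanning arborescences of a network.
\emph{Networks} 10, 1980.

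\bibitem[Cha00]{Cha00}
B.~Chazelle.
A minimum spanning tree algorithm with inverse-Ackermann type complexity.
\emph{J. ACM} 47, 2000.

\bibitem[CLSSW19]{CLSSW19}
D.~Chakrabarty, Y.~T.~Lee, A.~Sidford, S.~Singla, and S.~C.~Wong.
Faster matroid intersection. \emph{FOCS}, 2019.

\bibitem[DRT92]{DRT92}
B.~Dixon, M.~Rauch, and R.~E.~Tarjan.
Verification and sensitivity analysis of minimum spanning trees in linear time.
\emph{SIAM J. Comput.} 21, 1992.

\bibitem[DSST89]{DSST89}
J.~R.~Driscoll, N.~Sarnak, D.~D.~Sleator, and R.~E.~Tarjan.
Making data structures persistent.
\emph{J. Comput. Syst. Sci.} 38, 1989.

\bibitem[dVG25]{dVG25}
T.~de Vos and M.~Grilnberger.
Dynamic matroids: base packing and covering. arXiv:2511.15460, 2025.

\bibitem[EGIN97]{EGIN97}
D.~Eppstein, Z.~Galil, G.~F.~Italiano, and A.~Nissenzweig.
Sparsification---a technique for speeding up dynamic graph algorithms.
\emph{J. ACM} 44, 1997. Preliminary version in FOCS 1992.

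\bibitem[Epp92]{Epp92}
D.~Eppstein. Finding the $k$ smallest spanning trees. \emph{BIT} 32, 1992.

\bibitem[Epp98]{Epp98}
D.~Eppstein. Finding the $k$ shortest paths. \emph{SIAM J. Comput.} 28, 1998.

\bibitem[Epp14]{Epp14}
D.~Eppstein. $k$-best enumeration. arXiv:1412.5075, 2014.

\bibitem[Fre85]{Fre85}
G.~N.~Frederickson.
Data structures for on-line updating of minimum spanning trees, with
applications. \emph{SIAM J. Comput.} 14, 1985.

\bibitem[Fre97]{Fre97}
G.~N.~Frederickson.
Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest
spanning trees. \emph{SIAM J. Comput.} 26, 1997. Preliminary version in FOCS
1991.

\bibitem[Gab77]{Gab77}
H.~N.~Gabow.
Two algorithms for generating weighted spanning trees in order.
\emph{SIAM J. Comput.} 6, 1977.

\bibitem[Hei89]{Hei89}
J.~Hein.
An optimal algorithm to reconstruct trees from additive distance data.
\emph{Bull. Math. Biol.} 51, 1989.

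\bibitem[HLT01]{HLT01}
J.~Holm, K.~de Lichtenberg, and M.~Thorup.
Poly-logarithmic deterministic fully-dynamic algorithms for connectivity,
minimum spanning tree, 2-edge, and biconnectivity. \emph{J. ACM} 48, 2001.

\bibitem[HQ85]{HQ85}
H.~W.~Hamacher and M.~Queyranne.
$K$ best solutions to combinatorial optimization problems.
\emph{Ann. Oper. Res.} 4, 1985.

\bibitem[KIM81]{KIM81}
N.~Katoh, T.~Ibaraki, and H.~Mine.
An algorithm for finding $K$ minimum spanning trees.
\emph{SIAM J. Comput.} 10, 1981.

\bibitem[KKT95]{KKT95}
D.~R.~Karger, P.~N.~Klein, and R.~E.~Tarjan.
A randomized linear-time algorithm to find minimum spanning trees.
\emph{J. ACM} 42, 1995.

\bibitem[Law72]{Law72}
E.~L.~Lawler.
A procedure for computing the $K$ best solutions to discrete optimization
problems and its application to the shortest path problem.
\emph{Management Sci.} 18, 1972.

\bibitem[Mur68]{Mur68}
K.~G.~Murty.
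An algorithm for ranking all the assignments in order of increasing cost.
\emph{Oper. Res.} 16, 1968.

\bibitem[Ngu19]{Ngu19}
H.~L.~Nguyen.
A note on Cunningham's algorithm for matroid intersection.
arXiv:1904.04129, 2019.

\bibitem[NSW17]{NSW17}
D.~Nanongkai, T.~Saranurak, and C.~Wulff-Nilsen.
Dynamic minimum spanning forest with subpolynomial worst-case update time.
\emph{FOCS}, 2017.

\bibitem[Oxl11]{Oxl11}
J.~Oxley. \emph{Matroid Theory}, second edition. Oxford University Press, 2011.

\bibitem[Tar82]{Tar82}
R.~E.~Tarjan.
Sensitivity analysis of minimum spanning trees and shortest path trees.
\emph{Inf. Process. Lett.} 14, 1982.

\end{thebibliography}
\end{document}
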